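# The exponent 4/3 separates rigidity from flexibility for the two-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the integrability threshold for the transport of vorticity by weak solutions of the 2D Euler equations. If $\omega\in L^\infty_tL^p_x$ with $p\ge 4/3$, every weak solution is Lagrangian and renormalized. If $p<4/3$, any two smooth states with the same mean are joined by a weak solution with $\omega\in C_tL^p_x$. In particular, for smooth initial data, uniqueness and conservation of energy hold in the class $\omega\in L^\infty_tL^p_x$ if and only if $p\ge4/3$.

## 1. Introduction

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. A *weak solution* is a divergence-free $u\in C_{\rm weak}([0,T];L^2(\mathbb T^2))$ satisfying
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=0$$
in distributions. We write $\omega=\operatorname{curl}u$. The solution is *renormalized* if $\partial_tb(\omega)+\operatorname{div}(u\,b(\omega))=0$ for every $b\in C_c^\infty(\mathbb R)$.

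The following was known about the class $\omega\in L^\infty_tL^p_x$.

* Energy is conserved for $p\ge3/2$ [2, 3]. Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy [3] asked whether non-conservative solutions exist with $p<3/2$.
* Bruè, Colombo and Kumar [1] constructed non-conservative, non-renormalized solutions for $p$ slightly above $1$. Their Problem 1.5 asks for the exponent $p^*$ above which all weak solutions are renormalized and below which some are not. They record $1+\frac1{6500}<p^*\le2$, where the upper bound comes from DiPerna–Lions theory [7, 12]. By analogy with linear transport, they tentatively suggest $p^*=3/2$.
* R. Colombo and Sorella [6] recently proved renormalization for $p\ge3/2$.

The recent non-uniqueness results [4, 5] concern a different phenomenon: their solutions are renormalized and start from unbounded vorticity.

We prove that $p^*=4/3$, with the endpoint on the rigid side.

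**Theorem A (rigidity).** *Let $u$ be a weak solution with $\omega\in L^{4/3}((0,T)\times\mathbb T^2)$ and $\omega_0=\omega(0)\in L^1$. Let $X$ be the DiPerna–Lions flow of $u$. Then, for every $t$,*
$$\omega(t,X(t,a))=\omega_0(a)\quad\text{for a.e. }a .$$
*In particular $u$ is renormalized, and $\|\omega(t)\|_{L^q}=\|\omega_0\|_{L^q}$ for $1\le q\le\infty$.*

**Theorem B (flexibility).** *Let $1\le p<4/3$ and $T>0$. Let $u_0,u_T$ be smooth divergence-free fields with the same mean. There is a weak solution $u\in C([0,T];W^{1,p}(\mathbb T^2))$ with $u(0)=u_0$ and $u(T)=u_T$.*

**Corollary.** *Consider weak solutions with $\omega\in L^\infty_tL^p_x$.*

1. *All of them are renormalized if and only if $p\ge4/3$.*
2. *Let $p\ge4/3$. Then $\omega_0\in L^{3/2}$ implies conservation of energy, and $\omega_0\in L^\infty$ implies that $u$ is the Yudovich solution.*
3. *Let $p<4/3$. Then every smooth datum has infinitely many non-conservative solutions, and there are nonzero solutions with compact support in time.*

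Item 2 follows from Theorem A, [3, Theorem 1] and Yudovich's uniqueness theorem for bounded vorticity [16]. The other items are immediate.

We do not settle energy conservation when $4/3\le p<3/2$ and $\omega_0\notin L^{3/2}$. Theorem A shows that a counterexample in that range would have to transport its vorticity exactly.

Throughout, $\langle x\rangle=1+|x|$. The notation of Section 2 is independent of that of Sections 3 and 4.

## 2. Proof of Theorem A

The nonlinearity sees only the Hessian of a test function for the vorticity. A stress concentrated on a set of small length can therefore be hidden from the test function. This idea goes back to the concentration-cancellation of DiPerna and Majda [8]. We combine a quantitative form of it with Hedberg's pointwise interpolation argument [10].

**Lemma 1.** *Let $\phi\in C_c^2(B_r(z))$ with $|\nabla^2\phi|\le1$, and let $0<h\le r/10$. Let $Z$ be an open set covered by discs whose radii sum to at most $h/20$. There is $\tilde\phi\in W^{2,\infty}$, supported in $B_{2r}(z)$, with*
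$$|\phi-\tilde\phi|\le Ch^2,\qquad|\nabla^2\tilde\phi|\le C\,1_{Z^c}.$$

*Proof.* For $b\in[0,h)^2$, triangulate the plane by the lines $x_1\in b_1+h\mathbb Z$, $x_2\in b_2+h\mathbb Z$ and $x_1+x_2\in b_1+b_2+h\mathbb Z$. The piecewise affine interpolant $\phi_b$ satisfies $|\phi-\phi_b|\le Ch^2$. Its Hessian is bounded by $Ch$ times length measure on the lines. The average of this bound over $b$ is a constant times Lebesgue measure.

A disc of radius $\varrho$ meets the lines for at most a fraction $7\varrho/h$ of all $b$. So the lines miss $Z$ for at least half of all $b$. Average $\phi_b$ over these. ∎

### A pointwise estimate in a moving frame

Fix a radial mollifier $\varphi\in C_c^\infty(B_1)$ and put $u_r=u*\varphi_r$. Let $u$ be as in Theorem A but with arbitrary period, regarded as a field on $\mathbb R^2$. Let
$$\dot Y=u_1(t,Y),\qquad \dot A=\nabla u_1(t,Y)A,\quad A(0)=I,\qquad x(t,z)=Y(t)+A(t)z .$$
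Then $\det A=1$. With $M$ the Hardy–Littlewood maximal operator in $z$, define
$$\Omega(t,z)=\omega(t,x(t,z)),\qquad v(t,z)=u(t,x(t,z))-u_1(t,Y)-\nabla u_1(t,Y)Az,$$
$$g=1+M\Omega,\qquad G(z)=1+|\Omega(0,z)|+\int_0^Tg(t,z)^{4/3}dt,$$
$$\lambda(z)=\langle z\rangle^{9/4}+\sup_{r\le1}\frac1r\int_{B_r(z)}G .$$
Assume that
$$\sup_t|A(t)|+G(0)+\int G(z)\min(|z|^{-1},|z|^{-9/4})\,dz\le L. \tag{1}$$
In this subsection, constants $C$ depend only on $L$.

Test the vorticity equation with $\phi(A^{-1}(x-Y))$. This function is transported by the divergence-free affine field subtracted in $v$, and that field has constant curl. Since $u(t)\in W^{1,4/3}\subset L^4$ for a.e. $t$, the remaining term is $\int(\operatorname{curl}_xv)\,v\cdot\nabla_x\phi$. Integrating by parts gives
$$\Big|\int(\Omega(t)-\Omega(0))\phi\,dz\Big|\le C\int_0^T\!\!\int|v|^2|\nabla^2\phi|\,dz\,dt. \tag{2}$$
By mollification, (2) holds for compactly supported $\phi\in W^{2,\infty}$ whenever $\omega(t)\in L^1_{\rm loc}$.

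**Lemma 2.** *Under (1), $\ |v(t,z)|\le C\lambda(z)\,(g(t,z)+g(t,0))^{2/3}$ almost everywhere.*

*Proof.* Set
$$J(t,z,r)=\sup\Big\{\Big|\int\Omega(t)\phi\Big|:\ \phi\in C^2_c(B_r(z)),\ |\nabla^2\phi|\le1\Big\}.$$
Clearly $J\le Cr^4g(t,z)$.

The radial mean-zero function $\varphi_1-\varphi_2$ equals $\Delta\Theta$ with $\Theta\in C_c^\infty(B_2)$. Hence $D_r:=u_r-u_{2r}=r^2\nabla^\perp\Theta_r*\omega$, and
$$|\nabla^jD_r(t,x(t,z'))|\le Cr^{-3-j}J(t,z,3Lr)\qquad(|z'-z|\le r,\ j\le2). \tag{3}$$

Let $K\ge1$ be the best constant in the asserted inequality. It is finite. Indeed, (3) gives $|u-u_r|\le Crg$, the bound $u\in L^\infty_tL^2_x$ gives $|u_r|\le C_u/r$ for $r\le1$, and we may take $r=g^{-1/2}$. By the definition of $K$,
$$\int_0^T|v(t,z)|^2dt\le CK^2\lambda(z)^2G(z). \tag{4}$$
We will show that $K\le CK^{2/3}$.

*Step 1: the set where $\lambda$ is large.* Fix $z,r$ and put $\Lambda=\lambda(z)+r^{9/4}$. By (1) and the definition of $\lambda$,
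$$\int_{B_\varrho(z)}G\le C\Lambda\min(\varrho,1)\qquad\text{for }\varrho\le3\max(r,1). \tag{5}$$
For $N\ge1$ and a large constant $C_1$, consider the open set
$$Z=B_{2r}(z)\cap\{\lambda>C_1N\Lambda\}.$$
Each $y\in Z$ has a radius $\varrho\le1$ with $\int_{B_\varrho(y)}G>C_1N\Lambda\varrho/2$. We must have $\varrho<r$, since otherwise $B_\varrho(y)\subset B_{3\varrho}(z)$, contradicting (5). By Vitali's covering lemma and (5), $Z$ is covered by discs whose radii sum to at most $Cr/(C_1N)\le r/(200N)$.

*Step 2: an improved bound on $J$.* Apply Lemma 1 with $h=r/(10N)$. Estimate $\phi-\tilde\phi$ in the supremum norm, and use (2), (4) and (5) for $\tilde\phi$. The initial vorticity contributes at most $Cr^2\int_{B_{2r}(z)}G$, and $r\le\Lambda$. Thus
$$J\le CN^{-2}r^4g+CK^2N^2\Lambda^3\min(r,1).$$
This holds trivially for $N<1$ too. Optimizing in $N$,
$$J(t,z,r)\le CK\Lambda^{3/2}\min(r,1)^{1/2}\,r^2\,g(t,z)^{1/2}. \tag{6}$$

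*Step 3: summation over dyadic $r$.* If $r\le\langle z\rangle$, then $\Lambda\le C\lambda(z)$. So
$$\sum_{r\le\langle z\rangle}|D_r(t,x(t,z))|\le C\sum_r\min\big(rg,\ K\lambda^{3/2}g^{1/2}r^{-1/2}\big)\le CK^{2/3}\lambda g^{2/3}. \tag{7}$$
At the origin, for $r\ge1$, we have $\Lambda\le Cr^{9/4}$ by (1). Take the geometric mean of (6) and the trivial bound, with weights $2/3$ and $1/3$. This gives
$$|\nabla^jD_r(t,x(t,z'))|\le CK^{2/3}g(t,0)^{2/3}r^{2-j-1/12}\qquad(|z'|\le r). \tag{8}$$
With $x=x(t,z)$ and $\ell_r=D_r(Y)+\nabla D_r(Y)Az$, we have
$$v=\sum_{r\le\langle z\rangle}D_r(x)-\sum_{1\le r\le\langle z\rangle}\ell_r+\sum_{r>\langle z\rangle}\big(D_r(x)-\ell_r\big).$$
By (8) and Taylor's formula, the last two sums are at most $CK^{2/3}g(t,0)^{2/3}\langle z\rangle^2$. Together with (7), this gives $K\le CK^{2/3}$. ∎

### Conclusion

Return to $\mathbb T^2$, and let $X_s$ be the measure-preserving flow of $u_s$. Apply the construction above to the solution $s^{-1}u(t,sx)$, with $Y=X_s(t,a)/s$. Then $\Omega(t,z)=\omega(t,X_s(t,a)+sAz)$.

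Given $\eta>0$, there is an $L$, independent of $s$, such that (1) holds for $a$ in a set $E_s$ of measure at least $1-\eta$. To see this, note first that $\int_0^T|\nabla u_s|(t,X_s)dt$ is bounded in $L^1(da)$. This bounds $A$ off a small set. Where $A$ is bounded, $M\Omega(t,z)\le C\,M\omega(t,X_s+sAz)$. Now substitute $y=Az$ and use measure preservation, the $L^{4/3}$ maximal inequality and Chebyshev's inequality.

Fix $\phi\in C_c^\infty(B_1)$ with integral $1$. For $a\in E_s$, use Step 1 with $z=0$, $r=1$ and a fixed large $N$. Lemma 1 gives a uniformly bounded $\tilde\phi$ with $\int\tilde\phi\ge1/2$, whose Hessian is bounded and vanishes outside $B_2\cap\{\lambda\le C\}$. By (2), for a.e. $t$,
$$|\Omega(t,0)-\Omega(0,0)|\le C\sum_{t'\in\{0,t\}}\int_{B_2}|\Omega(t',z)-\Omega(t',0)|\,dz+C\int_0^T\!\!\int_{B_2\cap\{\lambda\le C\}}|v|^2 .$$

Integrate over $a\in E_s$ and let $s\to0$. The first term tends to zero by continuity of translations in $L^1$. By Lemma 2, the second is at most
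$$C\int_0^T\!\!\int_{\mathbb T^2}\!\int_{|y|\le2L}\min\Big(|V_s|^2,\ \big(1+M\omega(t,x+sy)+M\omega(t,x)\big)^{4/3}\Big)dy\,dx\,dt,$$
where $V_s=s^{-1}(u(x+sy)-u_s(x))-\nabla u_s(x)y$. We have $V_s\to0$ in measure, and the second argument of the minimum is equi-integrable. So this term also tends to zero.

Thus $\omega(t)\circ X_s(t)\to\omega_0$ in measure for a.e. $t$. Since $u\in L^1_tW^{1,1}_x$ is divergence-free, $X_s(t)$ converges in measure to the invertible, measure-preserving map $X(t)$ [7]. Hence $\omega(t)\circ X(t)=\omega_0$ for a.e. $t$. Both sides of the identity $\langle\omega(t),\phi\rangle=\int\omega_0\,\phi(X(t))$ are continuous in $t$, so the conclusion holds for every $t$. ∎

## 3. The iteration for Theorem B

Following [1], we cancel a stress by the time-averaged momentum flux of a small vortex dipole. The separation of errors in time and the finite Newton-type corrections are in the spirit of [9, 11].

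Two further features give the sharp exponent. The error is concentrated near one point at each time, and the dipoles run on closed curves. Their wake is then, to leading order, a vortex sheet of controlled mass, which can be erased one scale and one square at a time.

Let $\mathbb P$ be the projection onto mean-zero divergence-free fields. Put
$$\mathcal D=\mathbb P\operatorname{div},\qquad \mathcal Rf=\Delta^{-1}\big(\nabla\mathbb Pf+(\nabla\mathbb Pf)^T\big),\qquad a\odot b=a\otimes b+b\otimes a .$$
Then $\mathcal D\mathcal R=\mathbb P$. A *flow* is a divergence-free $u\in C_tC^K_x$ together with a symmetric tensor $R\in L^\infty_tC^K_x$ such that
$$\partial_tu+\mathcal D(u\otimes u)=\mathcal DR.$$

Since $p<4/3$, we can fix $\sigma\in(1,2)$ with
$$(1+\sigma/2)(2/p-1)>1. \tag{9}$$
Let $\epsilon>0$ be small depending on $p$ and $\sigma$. Set $\beta=1+\sigma/2-\epsilon\in(\sigma,2)$ and $K=\lceil2000\epsilon^{-5}\rceil$.

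An interval $I$ is a *window of level $U$* for a flow if there are $\ell\in[U^{-\beta},1]$ and $x_0\in\mathbb T^2$ such that $|I|=\ell/U$ and, on $I$, for $k\le K$,
$$|\nabla^ku|\le U^{1-\epsilon^2}\ell^{-k},\qquad|\nabla^kR|\le U^{-\sigma}\ell^{-2-k}\langle(x-x_0)/\ell\rangle^{-20}.$$

**Proposition 3.** *There are $c>0$ and $U_0>1$ with the following property. If $I$ is a window of level $U\ge U_0$ for $(u,R)$, there is a flow $(u',R')$ on $I$ such that:*

* *$u'=u$ at both endpoints of $I$;*
* *$\|u'-u\|_{C(I;W^{1,p})}\le U^{-c}$;*
* *$I$ is partitioned into finitely many windows for $(u',R')$, of levels at least $U^{1+c}$.*

*Proof of Theorem B.* Interpolate linearly between $u_0$ and $u_T$, and define a smooth $R$ using $\mathcal R$. Rescale to $(\lambda u(\lambda t),\lambda^2R(\lambda t))$, with $\lambda$ small and $TU_0/\lambda$ an integer. Then $[0,T/\lambda]$ splits into windows of level $U_0$ with $\ell=1$.

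Apply Proposition 3 in every window, repeatedly. After $q$ rounds all levels are at least $U_q=U_0^{(1+c)^q}$, so $\|R_q\|_{L^\infty_tL^1_x}\le CU_q^{-\sigma}$. The velocities converge in $C_tW^{1,p}\subset C_tL^2$, and their endpoint values do not change. The limit is a weak solution. Undo the scaling. ∎

## 4. Proof of Proposition 3

### 4.1 Normalization and conventions

Translate, and measure length in units of $\ell$ and velocity in units of $U$. Then $I=[0,1]$, the torus has side in $[1,U^2]$, and
$$|\nabla^ku|\le\kappa,\qquad|\nabla^kR|\le\delta\langle x\rangle^{-20}\qquad(k\le K).$$
Here
$$\kappa=U^{-\epsilon^2},\qquad\delta=U^{-2-\sigma}\ell^{-2}\in[U^{-4},U^{-2\epsilon}].$$
We also use
$$n=\lceil U^{\epsilon^3}\rceil,\qquad h=U^{-\epsilon^4},\qquad\rho=U^{-\epsilon^5},\qquad h_*=\rho h .$$
For small $\epsilon$, each of $\delta,\kappa,1/n,h$ is smaller than any prescribed power of its successor in the list $\delta,\kappa,1/n,h,\rho$.

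Constants in $\lesssim$ are independent of $U$ and of the flow. We write $A\lessapprox B$ for $A\lesssim n^CB$, where **$C$ is absolute**. In particular, $C$ does not depend on $\epsilon$ or on the order of differentiation. This notation absorbs logarithms and fixed powers of $h^{-1}$ and $\rho^{-1}$.

Except for bounds involving the original $(u,R)$, derivative estimates hold up to any finite order fixed in advance. A term is *negligible* if it is $O(U^{-M})$ in $L^\infty_tC^M_x$, where $M$ can be made as large as desired by fixing sufficiently many iterations and derivatives. These choices are made after $\epsilon$ and $K$ and are independent of $U$. Finally $U_0$ is taken large.

Let $P_s$ be a smooth radial Fourier cutoff, equal to $1$ on frequencies at most $1/s$ and to $0$ beyond $2/s$. Put $\Pi=P_{h_*}$. A function is *band-limited at scale $s$* if its frequencies are $O(1/s)$.

We use standard kernel bounds. A smooth homogeneous multiplier of degree $j\in\{-1,0,1\}$ has a kernel whose $k$th derivatives are $O(|x|^{-2-j-k})$. After composition with $P_s$, the bound becomes $O((s+|x|)^{-2-j-k})$. These bounds are uniform in the size of the torus.

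Finally, set
$$\|F\|_*=\int|F|\langle x\rangle^{2+\sigma}dx .$$
Note that $\|\langle x\rangle^{-6}\|_*\lesssim1$, because $\sigma<2$.

### 4.2 Recognizing new windows

Let $s\le\rho$ and $\rho^{-1/2}\le N\le U^{12}$. Suppose that an interval $I'$ satisfies
$$|I'|\ge s/N,\qquad s\ge\delta^{1/2}U^\epsilon N^{-\beta}. \tag{10}$$
Suppose also that on $I'$, for $k\le K$ and some curve with $|\dot X|\lesssim N$,
$$s^k|\nabla^ku'|\le o(1)\,\kappa N^{1/2},\qquad s^k|\nabla^kR'|\le o(1)\,\frac{\delta}{N^{\sigma}s^{2}}\Big\langle\frac{x-X(t)}s\Big\rangle^{-20}+U^{-1000}. \tag{11}$$
Here $o(1)\to0$ as $U\to\infty$.

Then $I'$ splits into windows of level at least $NU\ge U^{1+\epsilon^5/2}$. Indeed, choose $N'\in[N,2N]$ with $|I'|N'/s$ an integer, and take $U'=N'U$ and $\ell'=s\ell$. The second condition in (10) gives $\ell'\ge U'^{-\beta}$. The term $U^{-1000}$ is absorbed because $\delta N^{-\sigma}\ell'^{20}\gtrsim U^{-548}$.

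For $U^{-2}\le s\le h$, take a grid of squares $Q$ of side comparable to $s$, with centers $x_Q$ and an adapted smooth partition of unity $\chi_Q$. Put $\theta=1/(1+\sigma)$. Call a family $a_Q\ge0$ *cheap* if
$$\sum_Qb_Q\lesssim\rho^2,\qquad b_Q=(s^{2+\sigma}a_Q)^\theta+s^{2-\sigma/\beta}a_Q .$$
The sum of two cheap families is cheap. We say that $(a_Q)$ *dominates* a tensor $H$ if $|\nabla^kH|\lesssim\delta a_Qs^{-k}$ on $\operatorname{supp}\chi_Q$.

**Lemma 4.**

*(a) Given a cheap family, any interval of length $\gtrsim1/\log U$ can be partitioned into slots $I_Q$ with the following property. A stress on $I_Q$ with $k$th derivatives $O(\delta a_Q|I_Q|^{-1}s^{-k})$, supported in a disc of radius $O(s)$ that moves at speed $O(1)$, satisfies (10) and the stress bound in (11) for some admissible $N$.*

*(b) A family with $\sum a_Q\langle x_Q\rangle^{2+\sigma}\lesssim\rho^{-4}$ is cheap. If $H$ is band-limited at scale $s$ and $\|H\|_*\lesssim\delta s^2\rho^{-4}$, then such a family dominates $H$.*

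*(c) Let $\Gamma$ be a union of $n$ curves of length $\rho$, and let $d_s=s+\min(\operatorname{dist}(\cdot,\Gamma),\rho)$. For large fixed $\mu$, the family $a_Q=\kappa^{1/2}(s/d_s(x_Q))^\mu$ is cheap.*

*Proof.* (a) There are $O(U^8)$ squares, so we can arrange $|I_Q|\ge b_Q/\rho+U^{-12}$. Take $N=\max(s/|I_Q|,s^{-1/\beta})$. Then (10) holds, since $\delta^{1/2}U^\epsilon\le1$. The definition of $b_Q$ gives $a_Qs^2N^\sigma/|I_Q|\le\rho$, which is the stress bound.

(b) Since $(2+\sigma)/\sigma>2$, Hölder's inequality gives $\sum a_Q^\theta\lesssim(\rho^{-4}s^{-2\sigma})^\theta$. Hence
$$\sum b_Q\lesssim(s^{2-\sigma}\rho^{-4})^\theta+s\rho^{-4}\lesssim\rho^2 .$$
For the second claim take $a_Q=\delta^{-1}s^{-2}\int|H(y)|\langle(y-x_Q)/s\rangle^{-10}dy$.

(c) We have $\sum a_Q\le\sum a_Q^\theta\lesssim\kappa^{\theta/2}n/s$. Squares farther than $\rho$ from $\Gamma$ are controlled by taking $\mu$ large. Thus $\sum b_Q\lesssim n\kappa^{\theta/2}(s^\theta+s^{1-\sigma/\beta})\lesssim\rho^2$. ∎

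### 4.3 The background and its linear response

The pair
$$\tilde u=P_\rho u,\qquad\tilde R=P_\rho R+\tilde u\otimes\tilde u-P_\rho(u\otimes u)$$
is a flow, and
$$|\nabla^k(u-\tilde u)|+|\nabla^k(R-\tilde R)|\lesssim\rho^{K-k}\le U^{-2000}\rho^{-k}\qquad(k\le K). \tag{12}$$

Write $\mathcal I=\int_0^t$. Starting from $\tilde u(0)$, iterate the map $u\mapsto\tilde u(0)-\mathcal I\mathcal D(u\otimes u)$ finitely often. Successive differences gain a factor $O(\kappa/\rho)$. We obtain a flow $(\bar u,\bar R)$ that is polynomial in $t$ and band-limited at scale $\rho$. It satisfies $\bar u(0)=\tilde u(0)$ and $|\bar u|\lesssim\kappa$, and $\bar R$ is negligible.

For a large fixed $l$, put
$$\mathcal Bz=\mathcal D(\bar u\odot z),\qquad\mathcal L=\partial_t+\mathcal B,\qquad\mathcal GF=\sum_{j\le l}(-\mathcal I\mathcal B)^j\mathcal D\mathcal IF .$$
Consider functions whose $k$th derivatives are $O(h_*^{-k}\langle x\rangle^{-3})$. The kernel bounds show that $\mathcal D$ preserves this class with a loss $O(h_*^{-1})$. So $\mathcal B$ gains $O(\kappa/h_*)$. Consequently:

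* **(G1)** If $\int_0^1|\nabla^kF|dt\lesssim a\,h_*^{-k}\langle x\rangle^{-3}$ with $a\le1$, then $|\nabla^k\mathcal GF|\lessapprox a\,h_*^{-k}\langle x\rangle^{-3}$, and $\mathcal L\mathcal GF-\mathcal DF$ is negligible.
* **(G2)** If $z=O(\langle x\rangle^{-3})$ is band-limited at scale $h_*$, with $z(0)=0$ and $\mathcal Lz=\mathcal DF$, then $z-\mathcal GF$ is negligible.
* **(G3)** For some fixed $k_0$, the value $\mathcal GF(1)$ depends only on the moments $\mathcal D\int_0^1t^kF\,dt$ with $k\le k_0$. This holds because $\mathcal B$ is polynomial in $t$.

The difference $z^0=\tilde u-\bar u$ solves
$$\mathcal Lz^0=\mathcal DF^0,\qquad F^0=\tilde R-\bar R-z^0\otimes z^0 .$$
It is band-limited and $O(\kappa)$. So $b=\sup\langle x\rangle^3|z^0|$ satisfies $b\lessapprox\delta+\kappa b$. Hence
$$|\nabla^kz^0|\lessapprox\delta\rho^{-k}\langle x\rangle^{-3},\qquad\|F^0-\Pi R\|_*\lessapprox\delta^2. \tag{13}$$
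We will replace $z^0$ by a path $Z$ with the same endpoint values.

### 4.4 Representing the stress by closed curves

Fix the shape of an elongated ellipse. Consider its copy of perimeter $\rho$, center $y$ and major axis $e_\vartheta=(\cos\vartheta,\sin\vartheta)$. Let $T_{y,\vartheta}$ be $\rho^{-1}\tau\otimes\tau$ times arclength on this copy, where $\tau$ is the unit tangent. A ring denotes the traceless part. We use three facts.

* The divergence of $\tau\otimes\tau\,ds$ is the curvature vector times $ds$. Its curl is, up to sign, the arclength derivative of the curvature times $ds$. So $\operatorname{curl}\operatorname{div}T_{y,\vartheta}$ is a **measure** of mass $O(\rho^{-2})$.
* The divergence of $\int T_{y,\vartheta}\,d\vartheta$ is radial. So this tensor lies in $\ker\mathcal D$.
* $\int\mathring T_{y,\vartheta}\,dx$ is a fixed nonzero multiple of $e_\vartheta\otimes e_\vartheta-I/2$.

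By the last fact there is a constant $c_0$ such that the operator
$$\mathcal E\Sigma=c_0\iint(\Sigma(y):e_\vartheta\otimes e_\vartheta)\,\mathring T_{y,\vartheta}\,d\vartheta\,dy$$
fixes constant traceless symmetric tensors. It is convolution with a bounded measure supported in $B_\rho$.

Let $\hat R$ be the polynomial in $t$ of degree at most $k_0$ with
$$\int_0^{1/3}t^k\hat R\,dt=-\int_0^1t^k\mathring R\,dt\qquad(k\le k_0).$$
Put $\Sigma=\sum_{j<K}(I-\mathcal E)^j\hat R$. Then $|\Sigma|\lesssim\delta\langle x\rangle^{-20}$ and $|\mathcal E\Sigma-\hat R|\lesssim\rho^K\delta\langle x\rangle^{-20}$. For a large constant $C_0$, the density
$$\pi(t,y,\vartheta)=C_0\delta\langle y\rangle^{-20}+c_0\Sigma(t,y):e_\vartheta\otimes e_\vartheta$$
is positive. Moreover $\iint\pi\,T_{y,\vartheta}\,d\vartheta\,dy=\mathcal E\Sigma$ modulo $\ker\mathcal D$.

Split $[0,1/3]$ into $n$ equal intervals $I_i$ with midpoints $t_i$. The measures $\int_{I_i}\pi\,dt$ all have the same mass $\alpha$, comparable to $\delta/n$. Sample $(y_i,\vartheta_i)$ independently from their normalizations, and write $T_i=T_{y_i,\vartheta_i}$.

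The variance of $\alpha\sum t_i^k\,\Pi T_i(x)$ is $O(\delta^2n^{-1}h_*^{-4}\langle x\rangle^{-20})$. Its expected distance from its mean in $\|\cdot\|_*$ is therefore $O(\delta n^{-1/2}h_*^{-2})$. Replacing $t_i^k$ by $t^k$ in the mean costs $O(\delta/n)$. By Markov's inequality we can fix a sample such that
$$\sum_i\langle y_i\rangle^4\lesssim n,\qquad\Big\|\Pi\Big(\alpha\sum_it_i^kT_i+\int_0^1t^kR\,dt\Big)\Big\|_*\lesssim\delta h^2\quad(k\le k_0), \tag{14}$$
where the second bound holds after subtracting an element of $\ker\mathcal D$.

Let $\Gamma\subset B_{n/2}$ be the union of the chosen ellipses, and put $\mathbf T=\alpha\sum T_i$. Then
$$\|\operatorname{curl}\operatorname{div}\mathbf T\|_*\lesssim\delta\rho^{-2}. \tag{15}$$

### 4.5 The dipole

We use the classical existence of travelling vortex pairs [13, 14, 15]. For every $q>1$ there are $c_1,c_2>0$ and a nonzero finite-energy solution of
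$$-\Delta\psi=(\psi-c_1x_2-c_2)_+^q\ \text{ in }\{x_2>0\},\qquad\psi=0\ \text{ on }\{x_2=0\},$$
whose right side has compact support.

Reflect oddly, and take $q$ large enough for all derivatives used below. We obtain a planar travelling wave $W$ with odd, compactly supported vorticity $\zeta_0$. It is the Leray projection of the compactly supported field $m_0=(\int_{x_2}^\infty\zeta_0,\,0)$. Rescaling amplitude and length, we may assume that it travels with velocity $e_1$ and that $\int m_0=e_1$.

The travelling wave equation says that $\operatorname{div}(W\otimes W-m_0\otimes e_1)$ is a gradient. Taking the Fourier transform and letting the frequency tend to zero gives
$$\int W\otimes W=e_1\otimes e_1+c_3I. \tag{16}$$

Let $\gamma_i$ parametrize the $i$th ellipse by arclength, and let $\nu=n\log^2U$. On $I_i$ set
$$\gamma(t)=\gamma_i(\varsigma(t)),\qquad\varsigma(t_i)=0,\qquad\dot\varsigma=v(t)=\nu\rho\,e^{-\nu|t-t_i|}=\nu(\rho-|\varsigma|).$$
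At the ends of $I_i$, the speed $v$ is smaller than every power of $U^{-1}$. We omit endpoint terms of this size. They produce negligible errors, as does subtracting an affine function of time from the field $w$ below so that it vanishes at the ends of $I_i$.

Put
$$r^2=\alpha/(\nu\rho^2),\qquad s_0=r/\kappa .$$
Then $\delta^{1/2}/n\le r\le\delta^{1/2}$. The point $\gamma(t)$ makes two laps, and its speeds on the two visits to any point add up to $\nu\rho$. Hence
$$r^2\int_{I_i}\dot\gamma\otimes\dot\gamma\,\delta_{\gamma(t)}\,dt=\alpha T_i,\qquad r^2\int_0^{1/3}\ddot\gamma\,\delta_{\gamma(t)}\,dt=\operatorname{div}\mathbf T. \tag{17}$$
Here $\delta_\gamma$ is a Dirac mass. The second identity follows from the first by integration by parts.

Let $\Phi_t$ be the Lagrangian flow of $\bar u$, so that $|\nabla^k(\Phi_t-\mathrm{id})|\lesssim\kappa\rho^{-k}$. Put $X=\Phi_t(\gamma(t))$ and $V=\dot X-\bar u(t,X)$. Then
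$$|\ddot\gamma|\lessapprox v\lessapprox1,\qquad|V-\dot\gamma|+|\dot V-\ddot\gamma|\lessapprox\kappa v .$$
Let $O(t)$ be the rotation taking $e_1$ to $V/|V|$, and define
$$m=|V|\,O\,m_0\big(O^{-1}(x-X)/r\big),\qquad w=\mathbb Pm,\qquad\zeta=\operatorname{curl}m .$$
These fields are set to zero for $t>1/3$. Let $W_t$ be the correspondingly rescaled planar wave. We have
$$|\nabla^kw|\lesssim vr^2(r+|x-X|)^{-2-k},$$
and $w-W_t=O(vr^2)$, with derivatives, on $B_{1/4}(X)$.

The identity $u\cdot\nabla u=\omega u^\perp+\nabla|u|^2/2$ and the travelling wave equation give
$$\mathcal Lw+\mathcal D(w\otimes w)=\mathbb P(\dot m+f), \tag{18}$$
where
$$\dot m=(\partial_t+\dot X\cdot\nabla)m,\qquad f=\zeta\,\big(\bar u-\bar u(X)+w-W_t\big)^\perp+(\operatorname{curl}\bar u)\,w^\perp .$$
The field $\dot m$ is supported in $B_{Cr}(X)$, has integral $r^2\dot V$, and satisfies $|\nabla^k\dot m|\lessapprox vr^{-k}$.

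Write $\varrho_r=r+\min(|x-X|,\rho)$. Then $|\nabla^kf|\lessapprox\kappa vr^2\varrho_r^{-2-k}$ and $\|f\|_{L^1}\lessapprox\kappa vr^2$. Splitting the kernel of $\mathcal R$ at distance $\varrho_r/2$ gives
$$|\nabla^k\mathcal R\dot m|+\kappa^{-1}|\nabla^k\mathcal Rf|\lessapprox vr^2\varrho_r^{-1-k}. \tag{19}$$

Set $g_0=P_{s_0}\mathcal R(\dot m+f)$, and let $\Psi$ be the kernel of $P_{s_0}\mathcal R$. Write $F^\sharp(t,\xi)=F(t,\Phi_t(\xi))$ and $\varrho=s_0+\min(|\xi-\gamma(t)|,\rho)$. Replacing $\dot m$ by a point mass costs a relative error $r/s_0=\kappa$. Replacing $\Phi_t$ by the identity and $\dot V$ by $\ddot\gamma$ costs a relative error $\lessapprox\kappa$. Therefore
$$\big|\nabla^k\big(g_0^\sharp-r^2\Psi(\xi-\gamma)\ddot\gamma\big)\big|\lessapprox\kappa\delta v\varrho^{-1-k}. \tag{20}$$
By (17), the time integral of the principal term is
$$G^0=P_{s_0}\mathcal R\operatorname{div}\mathbf T .$$
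Since $v\,dt$ is arclength, we also have
$$\sup_\xi\int_0^{1/3}v\varrho^{-1}dt\lessapprox1. \tag{21}$$

### 4.6 Erasing the wake

Let $s_j=2^js_0$, and let $J\lesssim\log U$ be the largest index with $s_J\le h$. Divide $[1/3,2/3]$ into equal stages $[t'_{j-1},t'_j]$, $1\le j\le J$. With $d_s$ as in Lemma 4(c), put $d=d_{s_0}$ on $[0,1/3]$ and $d=d_{s_j}$ in stage $j$. Define
$$\|S\|=\max_k\sup_{t,\xi}d^k|\nabla^kS^\sharp|,\qquad[g]=\max_k\sup_\xi\int_0^{2/3}d^k|\nabla^kg^\sharp|\,dt .$$
In estimates between these norms, the right side may involve finitely many more derivatives than the left. By (20) and (21), $[g_0]\lessapprox\delta$.

**A linear solution operator.** Given $g$, let $G=\mathcal Ig^\sharp$ and
$$H_1=(1-P_{s_1})G(t'_1),\qquad H_j=(1-P_{s_j})G(t_j')-(1-P_{s_{j-1}})G(t'_{j-1})\quad(j\ge2).$$
For $j\ge2$, equivalently,
$$H_j=(P_{s_{j-1}}-P_{s_j})G(t'_{j-1})+(1-P_{s_j})\big(G(t'_j)-G(t'_{j-1})\big).$$
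We have $|\nabla^kG|\le[g]d_{s_0}^{-k}$. The increment of $G$ during stage $j$ obeys the same bound with $d_{s_j}$. The kernels of $P_s$ decay rapidly and reproduce polynomials. So Taylor's formula gives, for every fixed $\mu$,
$$|\nabla^kP_{s_j}G|\lesssim[g]\,d_{s_j}^{-k},\qquad|\nabla^kH_j|\lesssim[g]\,s_j^{-k}(s_j/d_{s_j})^\mu. \tag{22}$$

Let $H_j^0$ be obtained from $H_j$ by replacing $G$ with $G^0$. Its frequencies are comparable to $1/s_j$, and it is a multiplier of order $-2$ applied to $\operatorname{curl}\operatorname{div}\mathbf T$. By (15),
$$\|H_j^0\|_*\lesssim\delta s_j^2\rho^{-2}. \tag{23}$$

At scale $s_j$, add the family of Lemma 4(b) that dominates $H_j^0$ to the family of Lemma 4(c). Partition stage $j$ into the corresponding slots $I_{j,Q}$. These slots do not depend on $g$. Let $\eta_{j,Q}(t)$ be $0$ before $I_{j,Q}$, affine on it, and $1$ after it. Define $\mathcal Sg$ and $\mathcal Cg$ by
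$$(\mathcal Sg)^\sharp=-G+\sum_{j,Q}\eta_{j,Q}\chi_QH_j,\qquad(\mathcal Cg)^\sharp=\sum_{j,Q}\dot\eta_{j,Q}\chi_QH_j .$$
At time $t_j'$ with $j\ge1$, we have $(\mathcal Sg)^\sharp=-P_{s_j}G(t_j')$. With $D_t=\partial_t+\bar u\cdot\nabla$, the definitions and (22) give
$$D_t\mathcal Sg+g=\mathcal Cg,\qquad\|\mathcal Sg\|\lesssim[g]. \tag{24}$$

**The nonlinear problem.** We seek $Z=w+z$ on $[0,2/3]$, with $z=\mathcal DS$. Multipliers of order zero act on $\|\cdot\|$ with a logarithmic loss, as one sees by splitting the kernel at a small multiple of $d$. In particular,
$$|\nabla^kz|\lessapprox\|S\|\,d^{-1-k}. \tag{25}$$

Write $z=\operatorname{div}\tilde S=\nabla^\perp\psi$, where $\tilde S=S-(\Delta^{-1}\operatorname{div}\operatorname{div}S)I$. Both $\tilde S$ and $\psi$ are of order zero in $S$. Since $\operatorname{div}\bar u=0$,
$$D_tz_i+z\cdot\nabla\bar u_i=\partial_jD_t\tilde S_{ij}-\partial_k(\partial_j\bar u_k\,\tilde S_{ij})-\operatorname{div}(\psi\nabla^\perp\bar u_i).$$
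Apply $\mathbb P$, and use $\mathbb P=\mathcal D\mathcal R$ on the last two terms. This gives $\mathcal Lz=\mathcal D(D_tS+\mathcal KS)$, with $\mathcal K$ linear and $\|\mathcal KS\|\lessapprox\kappa\|S\|$.

Let $\chi$ be a smooth cutoff to $B_{2s_0}(X)$, equal to $1$ on $B_{s_0}(X)$. By (18),
$$\mathcal LZ+\mathcal D(Z\otimes Z)=\mathcal D\big(D_tS+g_0+\mathcal N(S)+R^{\rm core}\big),$$
where
$$\mathcal N(S)=\mathcal KS+z\otimes z+(1-\chi)\,w\odot z,\qquad R^{\rm core}=(1-P_{s_0})\mathcal R(\dot m+f)+\chi\,w\odot z .$$

The $k$th derivatives of $(1-\chi)w$ are $\lessapprox\delta s_0^{-1}v\varrho^{-1-k}$, and $\varrho\ge d$. If $\|S\|,\|S'\|\lessapprox\delta$, then (21) and (25) give
$$[\mathcal N(S)-\mathcal N(S')]\lessapprox(\kappa+\delta/s_0^2)\|S-S'\|\lessapprox\kappa\|S-S'\| .$$
Iterate $S\mapsto\mathcal S(g_0+\mathcal N(S))$ finitely often, starting from zero. We obtain $S=\mathcal Sg$ with $\|S\|\lessapprox\delta$ and $[g-g_0]\lessapprox\kappa\delta$. The resulting $Z$ satisfies $Z(0)=0$ and
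$$\mathcal LZ+\mathcal D(Z\otimes Z)=\mathcal DR^1,\qquad R^1=R^{\rm core}+\mathcal Cg+\text{negligible}. \tag{26}$$

By (20)–(22), $H_j-H_j^0$ is dominated by the family in Lemma 4(c). Thus **Lemma 4(a) applies to $\mathcal Cg$ in every slot**.

By (19), (25) and Taylor's formula, up to a negligible term,
$$|\nabla^kR^{\rm core}|\lessapprox r^{1-k}\langle(x-X)/s_0\rangle^{-20}\le\kappa^{-20}r^{1-k}\langle(x-X)/r\rangle^{-20}. \tag{27}$$
The stress $R^1$ is negligible outside $B_n$. Summing (23) over $j$ and adding the smaller remaining terms gives
$$\int_0^{2/3}\|R^1\|_*\,dt\lesssim\delta h^2\rho^{-2}. \tag{28}$$

### 4.7 Reaching the exact endpoint

On $[0,2/3]$ we have $\mathcal L\Pi Z=\mathcal DF$, where
$$F=\Pi(R^1-Z\otimes Z)+\bar u\odot\Pi Z-\Pi(\bar u\odot Z).$$
Extend $F$ by zero to $[0,1]$. We show that its moments nearly equal those of $F^0$.

Outside $B_n$, $|\nabla^kZ|\lessapprox\delta\rho^{-k}$. So outside $B_{2n}$ the operator $\Pi$ changes $Z$ and $\bar u\odot Z$ only negligibly. On $B_{3n}$, the pointwise bounds give
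$$\|Z\|_{L^1}+\|w\|_{L^2}^2\lessapprox\delta,\qquad\|z\|_{L^2}^2\lessapprox\delta^2/s_0\le\kappa^2\delta. \tag{29}$$
In the identity $\Pi Z=\mathcal D\Pi\,\mathcal I(R^1-Z\otimes Z-\bar u\odot Z)$, split the source at $B_{2n}$. As in (13), the quantity $b=\sup\langle x\rangle^3|\Pi Z|$ satisfies $b\lessapprox\delta+\kappa b$. Therefore
$$|\nabla^k\Pi Z|\lessapprox\delta h_*^{-k}\langle x\rangle^{-3}. \tag{30}$$

By (29) and (30), each of the following contributes $\lessapprox\kappa\delta$ to $\|F\|_*$:

* the commutator involving $\bar u$;
* $Z\otimes Z$ outside $B_{2n}$;
* $z\otimes z+w\odot z$ inside $B_{2n}$;
* $w\otimes w$ on $B_{2n}\setminus B_{\sqrt r}(X)$.

On $B_{\sqrt r}(X)$, replace $w\otimes w$ by a point mass at $\gamma(t)$. After applying $\Pi$, this costs a relative error $O((\sqrt r+\kappa)/h_*)$. By (16),
$$\big\|F-\Pi R^1+r^2\Pi\big((\dot\gamma\otimes\dot\gamma+c_3v^2I)\delta_\gamma\big)\big\|_*\lessapprox\kappa\delta,$$
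where the point mass is absent for $t>1/3$. In particular $\int\|F\|_*dt\lessapprox\delta$. Since $F$ is band-limited, (G1) applies to it with $a\lessapprox\delta$.

Combining the last display with (13), (14), (17) and (28), we find tensors $A_k$, $k\le k_0$, such that
$$\mathcal D\int_0^1t^k(F^0-F)\,dt=\mathcal DA_k,\qquad\|A_k\|_*\lesssim\delta h^2\rho^{-2}=\delta h_*^2\rho^{-4}. \tag{31}$$
After applying a wider Fourier cutoff, we may assume that the $A_k$ are band-limited at scale $h_*$.

At scale $h_*$, take a family from Lemma 4(b) that dominates all the $A_k$, and add $\kappa\langle x_Q\rangle^{-6}$ to it. The result is cheap. Divide $[2/3,1]$ into $k_0+1$ equal intervals, and partition each in the same way into slots $I_{Q,j}$, $0\le j\le k_0$.

For fixed $Q$, the matrix of averages of $t^k$ over $I_{Q,j}$ is the product of a Vandermonde matrix with separated nodes and a bounded unitriangular matrix. So it has a uniformly bounded inverse $(c^Q_{jk})$. For any tensors $B=(B_k)$, the stress
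$$\mathcal VB=\sum_{Q,j,k}|I_{Q,j}|^{-1}1_{I_{Q,j}}(t)\,c_{jk}^Q\,\chi_QB_k$$
satisfies $\int t^k\mathcal VB\,dt=B_k$.

Starting from $Y=0$, iterate
$$Y\mapsto\mathcal G\big(F+\mathcal VB-1_{t>2/3}\,Y\otimes Y\big),\qquad B_k=A_k+\int_{2/3}^1t^k\,Y\otimes Y\,dt .$$
By (G1), all iterates satisfy
$$|\nabla^kY|\lessapprox\delta h_*^{-k}\langle x\rangle^{-3}, \tag{32}$$
and successive differences gain a factor $\lessapprox\delta$. The chosen family dominates each $B_k$, so **Lemma 4(a) applies to $\mathcal VB$ in every slot**. After finitely many steps,
$$\mathcal LY+\mathcal D(Y\otimes Y)=\mathcal D\mathcal VB+\text{negligible}\qquad\text{on }[2/3,1].$$

By (G2), (G3) and (31), we have $Y(1)=z^0(1)$ and $Y(2/3)=\Pi Z(2/3)$ up to negligible terms. Also $(1-\Pi)Z(2/3)$ is negligible, by (25) and $d\ge h/2$. Correct these two mismatches by a negligible field affine in $t$, and continue $Z$ by the corrected $Y$.

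Now $Z(0)=0$ and $Z(1)=z^0(1)$. The equation in (26) holds on $[0,1]$, with $R^1=\mathcal VB+\text{negligible}$ on $[2/3,1]$.

### 4.8 Verification

Define
$$u'=u+Z-z^0,\qquad R'=R^1+\bar R+(R-\tilde R)+(u-\tilde u)\odot(Z-z^0).$$
This is a flow with the required endpoint values. Let $s$ be $r$ on $[0,1/3]$, $s_j$ in stage $j$, and $h_*$ on $[2/3,1]$. By (12), $s^k|\nabla^k(R'-R^1)|\le U^{-1500}$ for $k\le K$.

*Windows in $[1/3,1]$.* Here (13), (25) and (32) give $s^k|\nabla^ku'|\lesssim\kappa$. Lemma 4(a) supplies the remaining conditions in (10) and (11).

*Windows in $[0,1/3]$.* On each $I_i$ take $s=r$ and $N=(nU^\epsilon)^{1/\beta}$. Then (10) holds, because $r\ge\delta^{1/2}/n$. The velocity bound in (11) holds because $r^k|\nabla^ku'|\lessapprox1$. By (27), the stress bound follows from
$$n^C\kappa^{-20}\,r^3N^\sigma/\delta\le n^C\kappa^{-20}\,U^{-\epsilon}(nU^\epsilon)^{\sigma/\beta}=o(1).$$
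This is true for small $\epsilon$, since $\sigma<1+\sigma/2$.

*The Sobolev norm.* We have
$$\|\nabla w\|_{L^p}\lessapprox r^{2/p-1},\qquad\|\nabla z\|_{L^p(B_{2n})}\lessapprox\delta s_0^{1/p-2}\lessapprox r^{2/p-1}.$$
By (13), (30) and (32), all other contributions to $\|\nabla(u'-u)\|_{L^p}$ are $\lessapprox\delta$. The difference $u'-u$ has mean zero. Returning to the original units,
$$\|u'-u\|_{C(I;W^{1,p})}\lessapprox U(\delta^{1/2}\ell)^{2/p-1}=U^{1-(1+\sigma/2)(2/p-1)} .$$
By (9), for small $\epsilon$ and large $U$, the left side is at most $U^{-c}$. This proves Proposition 3 and Theorem B. ∎

## References

1. E. Bruè, M. Colombo, A. Kumar, *Flexibility of two-dimensional Euler flows with integrable vorticity*, arXiv:2408.07934.
2. A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, *Energy conservation and Onsager's conjecture for the Euler equations*, Nonlinearity 21 (2008).
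3. A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes, R. Shvydkoy, *On the Onsager conjecture in two dimensions* (2015); published as *Energy conservation in two-dimensional incompressible ideal fluids*, Comm. Math. Phys. 348 (2016).
4. H. Choi, *Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity*, arXiv:2610.37653.
5. M. P. Coiculescu, *Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$*, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.
6. R. Colombo, M. Sorella, *On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields*, arXiv:2612.02149.
7. R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).
8. R. J. DiPerna, A. Majda, *Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow*, J. Amer. Math. Soc. 1 (1988).
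9. V. Giri, R.-O. Radu, *The Onsager conjecture in 2D: a Newton–Nash iteration*, Invent. Math. 238 (2024).
10. L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).
11. P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).
12. M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig Lopes, *Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence*, Arch. Ration. Mech. Anal. 179 (2006).
13. J. Norbury, *Steady planar vortex pairs in an ideal fluid*, Comm. Pure Appl. Math. 28 (1975).
14. D. Smets, J. Van Schaftingen, *Desingularization of vortices for the Euler equation*, Arch. Ration. Mech. Anal. 198 (2010).
15. J. Yang, *Existence and asymptotic behavior in planar vortex theory*, Math. Models Methods Appl. Sci. 1 (1991).
16. V. I. Yudovich, *Non-stationary flows of an ideal incompressible fluid*, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
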